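\documentclass[11pt,twoside]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,dsfont}
\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lemma}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\def\R{\mathbb R}
\def\d{\partial}
\def\ep{\varepsilon}
\renewcommand\div{{\rm div}\,}
\def\curl{{\rm curl}\,}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\one{\mathds 1}
\def\hB{\dot B^{3/2}_{2,1}}
\numberwithin{equation}{section}

\begin{document}
\title[Partial regularity for the inhomogeneous Navier-Stokes equations]{Partial regularity and density patches for the three-dimensional inhomogeneous Navier-Stokes equations with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inhomogeneous Navier-Stokes equations; Partial regularity; Density patch}

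\begin{abstract}
We prove a Caffarelli-Kohn-Nirenberg theorem for viscous incompressible fluids with variable density in $\R^3$. The initial velocity is any finite energy field. The initial density is merely measurable and uniformly close to a positive constant, with a threshold independent of the velocity. We construct a global weak solution whose singular set has zero one-dimensional parabolic Hausdorff measure. The $\cC^{1,\ep}$ regularity of a density patch then persists for all time along every trajectory that avoids this set.

Several conclusions need no smallness at all. A patch with any jump, or surrounded by vacuum, never develops a mixing zone. If the initial density is positive and almost everywhere continuous, the singular set is negligible at every time. For smooth data, the blow-up set at the first singular time has zero area. The main tool is an epsilon-regularity theorem that uses neither the pressure nor a local energy inequality.
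\end{abstract}
\maketitle

\section*{Introduction}

A viscous incompressible fluid with density $\rho$, velocity $u$ and pressure $P$ filling $\R^3$ obeys the \emph{inhomogeneous Navier-Stokes equations}
\begin{equation}\tag{$INS$}
\left\{\begin{array}{l}
\d_t\rho+u\cdot\nabla\rho=0,\\
\rho(\d_tu+u\cdot\nabla u)-\Delta u+\nabla P=0,\\
\div u=0,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
Units are chosen so that the viscosity is $1$ and $0\le\rho_0\le1$.

Global finite energy weak solutions exist by the work of {\scshape Kazhikhov} \cite{AKM}, {\scshape Simon} \cite{Sim} and {\scshape Lions} \cite{Lio}. In his book, {\scshape Lions} asked what happens to a \emph{density patch}
\begin{equation}\label{eq:patch}
\rho_0=\eta_1\one_{\cD_0}+\eta_2\one_{\cD_0^c}
\end{equation}
carried by such a solution, in the first place when $\eta_2=0$. The density keeps taking two values. Do the two fluids remain separated by an interface, and is that interface regular?

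In the plane much is now known. Building on the Lagrangian approach of \cite{DM12}, {\scshape Danchin and X.~Zhang} \cite{DZ} propagated $\cC^{1,\ep}$ regularity, in any dimension, for a small jump and a small critical velocity. Large planar data were treated in \cite{LZ,GG}, and vacuum in \cite{DM19,PT,HSWZ1}. Critical and $L^2$ velocities are the subject of \cite{HSWZ2,SV,Vio}. All these results rest on the global regularity of the flow. In dimension three they are therefore confined to small velocities or short times, see \cite{DZ,DM19,PT} and, for well-posedness with bounded density, \cite{HPZ,PZZ,HSWZ2,HNS}.
\medbreak
For large three-dimensional data and \emph{constant} density, the substitute for global regularity is the partial regularity theory of {\scshape Scheffer} \cite{Sche} and {\scshape Caffarelli, Kohn and Nirenberg} \cite{CKN}. There exists a weak solution that is regular outside a closed set of zero parabolic length. To our knowledge, no counterpart was available for $(INS)$, even for smooth or nearly constant densities.

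The difficulty comes from the pressure. Since $\rho u$ is not divergence free,
\begin{equation}\label{eq:pressure}
-\Delta P=\div\div(\rho u\otimes u)+\d_t\,\div(\rho u).
\end{equation}
The last term is linear in $u$ and contains a time derivative. For a general bounded density, the known estimates do not make $Pu$ integrable, so the local energy inequality on which \cite{CKN} is based cannot be written. The pressure-free versions of the theory \cite{Wol,CLM,Kwo} use a modified local energy inequality. They split off a harmonic gradient $\nabla h$ from the velocity and absorb $\d_t\nabla h$ in the pressure. That device is lost here, because $\rho\,\d_t\nabla h$ is not a gradient.

This paper develops a partial regularity theory for $(INS)$ and applies it to {\scshape Lions'} question for arbitrarily large velocities.

\section{Results}

We write $z=(t,x)$ and $|z|:=\max(|t|^{1/2},|x|)$. The open balls for this parabolic distance are the cylinders $Q_r(z)$, and $Q_r:=Q_r(0)$. The associated Hausdorff measures are denoted by $\cP^k$ and the Euclidean ones on $\R^3$ by $\cH^k$. We denote by $\|f\|_{s,p,Q}$ the norm of $f\one_Q$ in $L^s_tL^p_x$, by $\mathbb P$ the Leray projector, and by $J_\ell$ the convolution in $x$ with a standard even mollifier supported in $B_\ell$. The Besov space $\hB$ has norm $\sum_j2^{3j/2}\|\dot\Delta_jf\|_{L^2}$. It is embedded in $\cC_b$, and
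$$\|f\|_{\hB}\le C\|\nabla f\|_{L^2}^{1/2}\|\nabla^2f\|_{L^2}^{1/2}.$$

Throughout, $u_0\in L^2$ is divergence free and $\rho_0$ is measurable with values in $[0,1]$. A \emph{weak solution} is a pair $\rho\in L^\infty\cap\cC(\R_+;L^1_{loc})$, $u\in L^2(\R_+;\dot H^1)$ that solves the conservative form of $(INS)$ in the sense of distributions, with data $(\rho_0,\rho_0u_0)$, and satisfies
$$\int\rho|u|^2(t)\,dx+2\int_0^t\|\nabla u\|_{L^2}^2\,d\tau\le\int\rho_0|u_0|^2\,dx\quad\hbox{for a.e. }t.$$

We obtain such solutions by turning the convection off whenever the enstrophy is too large, a variant of the truncation in \cite{CRK}. For a function $\chi(t)\in\{0,1\}$ with locally finitely many jumps, consider
\begin{equation}\tag{$INS_\chi$}
\left\{\begin{array}{l}
\d_t\rho+\div(\rho v)=0,\qquad v:=\chi u,\qquad\div u=0,\\
\d_t(\rho u)+\div(\rho v\otimes u)-\Delta u+\nabla P=0.
\end{array}\right.
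\end{equation}
A solution is called \emph{smooth} if $\rho-1$ and $u$ are continuous in time with values in every $H^k(\R^3)$, and $0<\inf\rho\le\rho\le1$. Let $(\rho_n,u_n)$ be the smooth solution with data
$$\rho_{0,n}:=\tfrac1n+\bigl(1-\tfrac1n\bigr)J_{1/n}\bigl(\rho_0\one_{B_n}+\one_{B_n^c}\bigr),\qquad u_{0,n}:=J_{1/n}u_0,$$
where $\chi=\chi_n$ is defined as follows. It equals $0$ until $\|\nabla u_n\|_{L^2}\le n$, then $1$ until $\|\nabla u_n\|_{L^2}=2n$, and this cycle is repeated.

\begin{prop}\label{p:exist}
The solutions $(\rho_n,u_n)$ are global, and a subsequence converges weakly. Every limit $(\rho,u)$ is a weak solution of $(INS)$ with $u\in L^1_{loc}([0,\infty[;\hB)$.
\end{prop}

Such limits will be called \emph{admissible solutions}. By \cite{DPL}, they have a measure preserving flow $\psi$, and $\rho(t,\psi(t,a))=\rho_0(a)$ for a.e. $a$. An \emph{integral curve} is any absolutely continuous solution of $\dot\gamma=u(t,\gamma)$. Here is our result on patches.

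\begin{thm}\label{t:patch}
Let $\rho_0$ be given by \eqref{eq:patch}, where $\cD_0\subset\R^3$ is a bounded Lipschitz domain, $\eta_1,\eta_2\ge0$ and $\max(\eta_1,\eta_2)=1$. Let $(\rho,u)$ be an admissible solution.
\begin{enumerate}
\item[(i)] For every $t\ge0$, the space is the disjoint union of two open sets $\cD_t$, $\cD'_t$ and of a compact set $\Gamma_t$, with $\rho(t)=\eta_1$ a.e. on $\cD_t$ and $\rho(t)=\eta_2$ a.e. on $\cD_t'$. The interface $\Gamma_t$ has zero volume. More precisely,
$$\bigl|\{x:\ {\rm dist}(x,\Gamma_t)<\delta\}\bigr|\le C_T|\log\delta|^{-3}\quad\hbox{for }\ t\le T,\ \ 0<\delta\le1/2.$$
\item[(ii)] If $\nabla u\in L^1(0,t;L^\infty)$ for all $t<T$, then $\Gamma_T$ is countably $2$-rectifiable, even if $T$ is a blow-up time.
\item[(iii)] Let $\ep\in]0,1[$. Assume that $\cD_0$ is of class $\cC^{1,\ep}$, that $u_0\in H^2$, and that $|\eta_1-\eta_2|\le c$, where $c>0$ depends only on $\ep$. There is a closed set $S\subset\,]0,\infty[\times\R^3$ with $\cP^1(S)=0$ and the following property. Let $\Sigma_t$ be the set of positions at time $t$ of the integral curves that meet $S$ during $[0,t]$. Then for every $t\geq0$, the set $\Sigma_t$ is closed and negligible, and $\Gamma_t\setminus\Sigma_t$ is a $\cC^{1,\ep}$ surface.
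\end{enumerate}
\end{thm}

At the first singular time, $\Sigma_t$ is a time slice of $S$. In case (iii), the interface at that time is thus $\cC^{1,\ep}$ outside a closed set of zero length.

Item (iii) follows from our main result, in which the density has no regularity whatsoever.

\begin{thm}\label{t:CKN}
For every $p\in[8,\infty[$ there is $c_p>0$ such that the following holds whenever $1-c_p\le\rho_0\le1$, for $u_0\in L^2$ of any size. Every admissible solution has $\d_tu,\nabla^2u,\nabla P\in L^{5/4}_{loc}(]0,\infty[\times\R^3)$ and satisfies the local energy inequality. There is a relatively closed set $S\subset\,]0,\infty[\times\R^3$ with
$$\cP^1(S)=0,$$
outside which $\d_tu$ and $\nabla^2u$ are locally in $L^{5/4}_tL^p_x$. In particular, outside $S$ the velocity is locally H\"older continuous and locally in $L^{5/4}_t\cC^{1,1-3/p}_x$.

If $u_0\in H^2$, then $u\in L^{5/4}(0,T_0;W^{2,p})$ and $S\subset\{t\ge T_0\}$ for some $T_0>0$.
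\end{thm}

We next remove the restriction on the variations of the density. Fix $\beta\in]0,1/4[$. We call a point \emph{regular} if, near that point, $u$ belongs to $L^1_t\cC^{1,\beta}_x$ and to the subcritical space $L^{10}_{t,x}$.

\begin{thm}\label{t:large}
\begin{enumerate}
\item[(i)] Let $\rho_0$ be continuous at almost every point, and let $(\rho,u)$ be an admissible solution. For a.e. $a$ with $\rho_0(a)>0$, the points $(t,\psi(t,a))$ are regular for all $t>0$. Consequently, at \emph{every} time $t>0$, the closed set of non-regular points carries no mass. It is negligible if $\rho_0>0$ a.e.
\item[(ii)] Let $(\rho,u)$ be any smooth solution of $(INS)$ on $[0,T[$, with $T<\infty$. There is a closed set $\Sigma$ with $\cH^2(\Sigma)=0$ such that every $x\notin\Sigma$ is the center of a ball $B$ with $u\in L^{10}(]0,T[\times B)\cap L^1(0,T;\cC^{1,\beta}(B))$.
\end{enumerate}
\end{thm}

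Both theorems rest on the following criterion. It is purely local: nothing is assumed about the pressure, nor about the density outside the cylinder.

\begin{thm}\label{t:eps}
There are absolute constants $c_0>0$ and $C$ with the following property. Let $(\rho,u)$ solve $(INS_\chi)$ in $Q_1$ in the sense of distributions, with $u$ bounded. If
$$|\rho-1|\le c_0\ \hbox{ in }Q_1\quad\hbox{and}\quad\alpha:=\|\nabla u\|_{2,2,Q_1}+\|u\|_{4,2,Q_1}\le c_0,$$
then $\|u\|_{4,6,Q_{1/16}}\le C\alpha$.
\end{thm}

Let us make the scope of these statements precise.
\begin{itemize}
\item The thresholds in Theorems \ref{t:patch}(iii) and \ref{t:CKN} depend neither on $u_0$ nor on $\cD_0$. These results are thus not perturbations of a given homogeneous flow.
\item The global statements concern admissible solutions. We claim nothing for other weak solutions.
\item For large density variations we do not reach $\cP^1(S)=0$, only the weaker bounds of Theorem \ref{t:large}. Heuristically, some restriction on $\rho$ should be needed in Theorem \ref{t:eps}. At high time frequencies the system reduces to $\rho\d_tu=-\nabla P$ with $\div(\rho^{-1}\nabla P)=0$, and for rough coefficients of large contrast $\nabla P$ need not be in $L^6_{loc}$, see \cite{Mey}.
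\item Beyond the first singular time, we have no bound on the area of $\Gamma_t\cap\Sigma_t$.
\end{itemize}
\medbreak
The proof of Theorem \ref{t:eps} has two ingredients. First, we integrate the momentum equation in time and read the result as a div-curl system \emph{at a fixed time}. This shows that the scaled $L^4_tL^2_x$ norm of $u$ stays small as long as the scaled dissipation does. Second, we select a cylinder whose boundary carries little dissipation at all scales. A continuity argument on a Whitney decomposition then shows that no concentration of the critical norm can enter through that boundary. This replaces the local energy inequality. Good slices were used for constant density by {\scshape Struwe} \cite{Str}, {\scshape Tao} \cite{Tao} and {\scshape Albritton, Barker and Prange} \cite{ABP}, together with energy or enstrophy estimates. Weighting by the distance to the boundary is in the spirit of \cite{Scho}, and limits of dissipation measures appear in \cite{Wu}. Treating $(1-\rho)\d_tu$ by maximal regularity goes back at least to \cite{HPZ}.

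For large variations we must find neighborhoods on which the density is nearly constant. We use the estimate of {\scshape Foias, Guillop\'e and Temam} \cite{FGT}, which requires only an upper bound on $\rho$. It yields a one-sided Lipschitz inequality of the type studied in \cite{CC,BCD}. For constant density this was observed by {\scshape Galeati} \cite{Gal}. We extend the inequality to two-dimensional measures, which gives the statements at the first singular time. The argument showing that most trajectories avoid a small set comes from \cite{Aiz,RS}.
\medbreak
Section \ref{s:patch} deduces Theorem \ref{t:patch} from Proposition \ref{p:exist} and Theorem \ref{t:CKN}. All the other results are proved in Section \ref{s:proof}. The linear estimates and the one-sided Lipschitz inequality are in the appendix.

\section{The density patch problem}\label{s:patch}

\subsection{Two lemmas on trajectories}
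For a continuous vector field $w$, set
$$g[w](x):=\sup_{y\ne x}\frac{|w(x)-w(y)|}{|x-y|}\cdotp$$
If $\gamma$ and $\tilde\gamma$ are integral curves of a time-dependent field $v$, Gronwall's lemma gives, for $t$ and $t'$ in any order,
\begin{equation}\label{eq:gronwall}
|\tilde\gamma(t)-\gamma(t)|\le|\tilde\gamma(t')-\gamma(t')|\,\exp\Bigl|\int_{t'}^tg[v](\tau,\gamma(\tau))\,d\tau\Bigr|,
\end{equation}
provided the integral is finite. Only one of the two curves appears in the exponential.

\begin{lemma}\label{l:traj}
Let $v\in L^1(0,T;\hB)\cap L^2(0,T;\dot H^1)$ be divergence free, with flow $\psi$. Set
$$G(a):=\int_0^T\bigl(g[v]+|v|^2\bigr)(t,\psi(t,a))\,dt.$$
Then $|\{G>\lambda\}|\le C\lambda^{-3}$ for all $\lambda>0$, where $C$ depends only on the two norms of $v$. Moreover, if $S\subset[0,T]\times\R^3$ and $\cP^3(S)=0$, then almost every trajectory avoids $S$.
\end{lemma}
\begin{proof}
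The space $L^{3,\infty}$ is normable and $\psi(t,\cdot)$ preserves the measure. Lemma \ref{l:g} with $d=3$ thus gives
$$\|G\|_{L^{3,\infty}}\le C\int_0^T\bigl(\|v\|_{\hB}+\|v\|_{L^6}^2\bigr)\,dt.$$
Cover $S$ by cylinders $Q_{r_i}(t_i,x_i)$ centered on $S$, with $\sum r_i^3$ arbitrarily small. If $G(a)\le L$, then $|\psi(t,a)-\psi(t',a)|^2\le L|t-t'|$. If this trajectory meets the $i$-th cylinder, then $|\psi(t_i,a)-x_i|\le(1+\sqrt L)r_i$. The set of all such $a$ has measure at most $C_L\sum r_i^3$.
\end{proof}

\begin{lemma}\label{l:first}
Let $v\in L^1(0,T;\hB)$ satisfy $\nabla v\in L^1(0,t;L^\infty)$ for all $t<T$. Its flow $\psi$ is continuous on $[0,T]\times\R^3$. For $\cH^2$-almost every $x\in\R^3$, there exist $a$ and $L$ such that $\psi(T,a)=x$ and
\begin{equation}\label{eq:bilip}
L^{-1}|b-a|\le|\psi(t,b)-\psi(t,a)|\le L|b-a|\quad\hbox{for all }\ b\in\R^3,\ t\in[0,T].
\end{equation}
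\end{lemma}
\begin{proof}
The maps $\psi_t:=\psi(t,\cdot)$ are homeomorphisms for $t<T$. They converge uniformly as $t\to T$, since $v\in L^1(0,T;L^\infty)$. Take $T_k\uparrow T$ and set
$$\gamma_k(t,x):=\psi_t\circ\psi_{T_k}^{-1}(x),\qquad G_k(t,x):=\int_t^{T_k}g[v](\tau,\gamma_k(\tau,x))\,d\tau.$$
Let $\mathcal B$ be the Borel set where $G_k(0,x)\to\infty$. If $x\notin\mathcal B$, then along a subsequence $G_k(0,x)\le\log L$ for some $L$, and $\gamma_k(0,x)$ tends to some $a$. Passing to the limit in \eqref{eq:gronwall} gives \eqref{eq:bilip}, and $\psi(T,a)=x$.

Suppose that $\cH^2(\mathcal B)>0$. By Frostman's lemma \cite[Th. 8.8]{Mat}, $\mathcal B$ carries a nonzero finite measure $\nu$ with $\nu(B_r(y))\le r^2$ for all balls. Fix $k$, and let $\nu_t$ be the image under $\gamma_k(t,\cdot)$ of the restriction of $\nu$ to $\{G_k(t,\cdot)\le1\}$. By \eqref{eq:gronwall}, two points of that set whose images lie in a ball of radius $r$ are at distance at most $2er$. Hence $\nu_t(B_r(y))\le Cr^2$. For $t_1<T_k$ we have
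$$\min\bigl(1,G_k(t_1,x)\bigr)=\int_{t_1}^{T_k}\one_{\{G_k(t,x)\le1\}}\,g[v](t,\gamma_k(t,x))\,dt.$$
Taking the $L^{2,\infty}(\nu)$ norm and applying Lemma \ref{l:g} to each $\nu_t$, we find
$$\nu\bigl(\{G_k(t_1,\cdot)\ge1\}\bigr)\le C\Bigl(\int_{t_1}^T\|v\|_{\hB}\,dt\Bigr)^2.$$
Since $\nabla v\in L^1(0,t_1;L^\infty)$, every $x\in\mathcal B$ has $G_k(t_1,x)\ge1$ for large $k$. By Fatou's lemma, $\nu(\mathcal B)$ obeys the same bound. Letting $t_1\to T$ gives a contradiction.
\end{proof}

\subsection{Arbitrary jumps}
We prove items (i) and (ii) of Theorem \ref{t:patch}. Let $K_t$ and $K'_t$ be the sets reached at time $t$ by the integral curves starting in $\overline{\cD_0}$ and in $\cD_0^c$, respectively. As $u\in L^1(0,t;\cC_b)$, they are closed by Ascoli's theorem, they cover $\R^3$ by Peano's theorem, and $K_t$ is bounded. Define
$$\Gamma_t:=K_t\cap K_t',\qquad\cD_t:=\R^3\setminus K_t',\qquad\cD'_t:=\R^3\setminus K_t.$$
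For a.e. $a$, the condition $\psi(t,a)\in\cD_t$ forces $a\in\cD_0$. Hence $\rho(t)=\eta_1$ a.e. on $\cD_t$, and likewise $\rho(t)=\eta_2$ a.e. on $\cD_t'$.

Let $G$ be given by Lemma \ref{l:traj} with $v=u$. Suppose that $\psi(t,a)$ is at distance less than $\delta$ from $\Gamma_t$, and that $G(a)\le\frac12|\log\delta|$. By \eqref{eq:gronwall}, the ball $B_{\sqrt\delta}(a)$ meets both $\overline{\cD_0}$ and $\cD_0^c$, so it meets $\d\cD_0$. Since $\psi(t,\cdot)$ preserves the measure,
$$\bigl|\{{\rm dist}(\cdot,\Gamma_t)<\delta\}\bigr|\le C\sqrt\delta+\bigl|\{G>\tfrac12|\log\delta|\}\bigr|\le C_T|\log\delta|^{-3}.$$
This proves (i).

Under the assumption of (ii), we have $\Gamma_T=\psi_T(\overline{\cD_0})\cap\psi_T(\cD_0^c)$. By Lemma \ref{l:first}, $\cH^2$-almost every $x\in\Gamma_T$ has a single preimage $a$. That preimage lies on $\d\cD_0$ and satisfies \eqref{eq:bilip} for some integer $L$. For fixed $L$, the map $\psi_T$ is Lipschitz on the set of such $a$. Up to an $\cH^2$-null set, $\Gamma_T$ is thus covered by countably many Lipschitz images of subsets of $\d\cD_0$. \qed

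\subsection{Small jumps}
To prove (iii), apply Theorem \ref{t:CKN} with $p\ge\max(8,3/(1-\ep))$. The set $S$ is closed in $[0,\infty[\times\R^3$, so $\Sigma_t$ is closed by Ascoli's theorem. By Lemma \ref{l:traj}, for a.e. $a$ the trajectory of $a$ avoids $S$ and $G(a)<\infty$. By \eqref{eq:gronwall}, it is then the only integral curve through $(t,\psi(t,a))$. So $\psi(t,a)\notin\Sigma_t$ for a.e. $a$, and $\Sigma_t$ is negligible.

Let $x\notin\Sigma_t$, and take an integral curve on $[0,t]$ ending at $x$. Its graph is compact and avoids $S$. Hence $u$ is in $L^1_t\cC^{1,\ep}_x$ on a neighborhood of that graph in $[0,t]\times\R^3$. By the Cauchy-Lipschitz theory, the backward integral curves from points near $x$ are unique, and they define a local $\cC^{1,\ep}$ diffeomorphism $\psi_t^{-1}$. Near $x$, the set $\Gamma_t$ is the preimage of $\d\cD_0$ under that map. \qed

\section{The proof of partial regularity}\label{s:proof}

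For $\zeta=(h,y)\in\R\times\R^3$ we use the difference operator
$$\diamond_\zeta u(t,x):=u(t+h,x+y)+u(t+h,x-y)-2u(t,x).$$
It is the sum of a second difference in space and of twice a first difference in time. In mixed Lebesgue norms, it is therefore bounded by $C|\zeta|^2\|(\d_tu,\nabla^2u)\|$.

\subsection{Global bounds}
These bounds hold for all densities.

\begin{lemma}\label{l:global}
Let $(\rho,u)$ be a smooth solution of $(INS_\chi)$ on $[0,T[$ with $\int\rho|u|^2(0)\,dx\le\cE$. Set $N:=1+\|\nabla u\|_{L^2}^2$ and $\Lambda:=\|\sqrt\rho\,\d_tu\|_{L^2}+\|\nabla^2u\|_{L^2}$. With absolute constants,
\begin{equation}\label{eq:H1}
N'+c\Lambda^2\le CN^3.
\end{equation}
With constants depending only on $T$ and $\cE$,
\begin{gather}
\int_0^T\bigl(N+\Lambda^2N^{-2}+\|u\|_{\hB}\bigr)\,dt\le C,\label{eq:FGT}\\
\int_h^T\!\!\int\rho(t)\,|u(t)-u(t-h)|^2\,dx\,dt\le Ch^{3/4}.\label{eq:Nik}
\end{gather}
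If $\rho\ge\underline\rho>0$ on a cylinder $Q_{2r}(z_0)\subset\,]0,T[\times\R^3$, then
\begin{equation}\label{eq:54}
\|\diamond_\zeta u\|_{1,1,Q_r(z_0)}\le C(T,\cE,r,\underline\rho)\,|\zeta|^{5/4}\quad\hbox{for }\ |\zeta|\le r.
\end{equation}
\end{lemma}
\begin{proof}
The energy equality bounds $\|\sqrt\rho u\|_{L^2}$ and $\int N\,dt$. Testing the momentum equation with $\d_tu$, and applying $\mathbb P$ to it, we get
$$N'+\|\sqrt\rho\,\d_tu\|_{L^2}^2\le\|v\cdot\nabla u\|_{L^2}^2,\qquad\|\nabla^2u\|_{L^2}\le\|\sqrt\rho\,\d_tu\|_{L^2}+\|v\cdot\nabla u\|_{L^2}.$$
As $\|v\cdot\nabla u\|_{L^2}\le CN^{3/4}\Lambda^{1/2}$, this gives \eqref{eq:H1}. Dividing by $N^2$ and integrating bounds $\int\Lambda^2N^{-2}dt$. Then \eqref{eq:FGT} follows from $\|u\|_{\hB}\le CN^{3/4}(\Lambda^2N^{-2})^{1/4}$.

For \eqref{eq:Nik} we follow the classical time translation argument of \cite{AKM,Sim}. Write $\tau f:=f(t)-f(t-h)$ and $b(t):=N(t)^{1/2}+N(t-h)^{1/2}$. We have $\rho(t)\tau u=\tau(\rho u)-(\tau\rho)\,u(t-h)$. Multiply by the divergence free field $\tau u$ and use both equations:
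$$\int\rho(t)|\tau u|^2dx=\int_{t-h}^t\!\int\Bigl((\rho v\otimes u-\nabla u)(t'):\nabla\tau u-(\rho v)(t')\cdot\nabla\bigl(u(t-h)\cdot\tau u\bigr)\Bigr)dx\,dt'.$$
Since $\|\rho v\|_{L^3}\le CN^{1/4}$, the right-hand side is at most
$$Cb(t)\int_{t-h}^tN^{3/4}dt'+Cb(t)^2\int_{t-h}^tN^{1/4}dt'.$$
The first integral is $O(h^{3/4})$ in $L^2_t$ by Young's inequality. The second is $O(h^{3/4})$ in $L^\infty_t$. As $b$ is bounded in $L^2$, we get \eqref{eq:Nik}.

To prove \eqref{eq:54}, let $\delta=|\zeta|$ and observe that
\begin{equation}\label{eq:good}
\int_{\{N\le\lambda\}}\Lambda\,dt\le\Bigl(\int\Lambda^2N^{-2}dt\Bigr)^{1/2}\Bigl(\lambda\int N\,dt\Bigr)^{1/2}\le C\lambda^{1/2}.
\end{equation}
We bound the $L^2_x$ norm of the second difference in space by $C\delta^2\Lambda$ if $N\le1/\delta$, and by $2\delta N^{1/2}\le2\delta^{3/2}N$ otherwise. Its contribution is $O(\delta^{3/2})$.

For a time difference of step $0<h\le\delta^2$, call $t$ \emph{good} if $N(t-h)\le c_1h^{-1/2}$. If $c_1$ is a small absolute constant, \eqref{eq:H1} then gives $N\le h^{-1/2}$ on $[t-h,t]$. By \eqref{eq:good} and the lower bound on $\rho$, the good times contribute $O(h^{3/4})$. The other times have measure $O(h^{1/2})$. By \eqref{eq:Nik} and the Cauchy-Schwarz inequality, they contribute $O(h^{1/4}h^{3/8})=O(\delta^{5/4})$.
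\end{proof}

\subsection{Local estimates}
In this subsection $(\rho,u)$ solves $(INS_\chi)$ on a cylinder in the sense of distributions, with $0\le\rho\le2$. The following quantities are invariant under the scaling $(\rho,u)\mapsto(\rho,\lambda u)(\lambda^2t,\lambda x)$:
$$E(r):=r^{-1/2}\|\nabla u\|_{2,2,Q_r},\qquad Y(r):=r^{-1}\|u\|_{4,2,Q_r},\qquad Z(r):=r^{-3/2}\|u\|_{2,2,Q_r}.$$
So is $\|u\|_{4,6,Q_r}$. We write $E(z,r)$ and $Y(z,r)$ when the center is $z$.

\subsubsection*{First step: the dissipation controls $Y$}

\begin{lemma}\label{l:decay}
There are absolute constants $\theta\in]0,1/2[$, $c_*>0$ and $C_1$ such that the following holds. Assume that $|\rho-1|\le c_*$ on $Q_{r_0}$ and that $E(r_0)+Y(r_0)<\infty$. Then $e_j:=E(\theta^jr_0)$ and $y_j:=Y(\theta^jr_0)$ satisfy, for all $0\le k\le j$,
\begin{equation}\label{eq:rec}
y_{j+1}\le\tfrac12y_j+C_1(m_{j,k}+m_{j,k}^2),\qquad m_{j,k}:=\sum_{i=j-k}^je_i+\theta^{k/2}y_{j-k}.
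\end{equation}
\end{lemma}
\begin{proof}
Rescale so that $\theta^jr_0=1$. Set $M:=E(1)+Z(1)$ and $K:=M+M^2$. We can choose $t'\in]-1,1[$ such that $\|u(t')\|_{L^2(B_1)}\le M$ and, for a.e. $t$,
$$\curl\bigl((\rho u)(t)-(\rho u)(t')-\div F(t)\bigr)=0\ \hbox{ in }B_1,\qquad F(t):=\int_{t'}^t(\nabla u-\rho v\otimes u)\,d\tau.$$
The embedding of $H^1(B_1)$ in $L^4(B_1)$ gives $\|F(t)\|_{L^2(B_1)}\le CK$.

Fix $t$ and $0<\ell\le1/4$. On $B_{3/4}$, the field $J_\ell u(t)$ has the same curl as
$$f:=J_\ell\bigl(((1-\rho)u)(t)+(\rho u)(t')+\div F(t)\bigr),$$
and $\|f\|_{L^2(B_{3/4})}\le c_*\|u(t)\|_{L^2(B_1)}+CK/\ell$. The field $J_\ell u(t)-\mathbb P(f\one_{B_{3/4}})$ is curl free and divergence free in $B_{3/4}$, hence harmonic. Its $L^2$ norm on $B_\theta$ is at most $C\theta^{3/2}$ times its $L^2$ norm on $B_{3/4}$. Adding the error $u-J_\ell u$, we obtain
$$\|u(t)\|_{L^2(B_\theta)}\le C(\theta^{3/2}+c_*)\|u(t)\|_{L^2(B_1)}+CK/\ell+\ell\|\nabla u(t)\|_{L^2(B_1)}.$$
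For the best choice of $\ell=\ell(t)$, the last two terms are at most $CK+C(K\|\nabla u(t)\|_{L^2(B_1)})^{1/2}$. The $L^4_t$ norm of this expression is at most $CK$. Therefore
$$Y(\theta)\le C(\theta^{1/2}+c_*\theta^{-1})Y(1)+C\theta^{-1}(M+M^2).$$
We fix $\theta$, then $c_*$, so that the first coefficient is at most $1/2$.

It remains to check that $Z(1)\le Cm_{j,k}$. Let $\bar u_R(t)$ be the mean of $u(t)$ on $B_R$, and $I:=]-1,1[$. By Poincar\'e's inequality, $Z(1)\le CE(1)+C\|\bar u_1\|_{L^2(I)}$. For $1\le R\le\theta^{-k}$, the Poincar\'e and H\"older inequalities give
$$\|\bar u_{\theta R}-\bar u_R\|_{L^2(I)}\le CE(R),\qquad\|\bar u_R\|_{L^2(I)}\le CR^{-1/2}Y(R).$$
Use the first bound for $R=\theta^{-1},\dots,\theta^{-k}$ and the second for $R=\theta^{-k}$.
\end{proof}

Although \eqref{eq:rec} is quadratic, no smallness of $y_0$ is needed to iterate it.

\begin{lemma}\label{l:seq}
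Let $(e_j)$ and $(y_j)$ be sequences in $[0,\infty[$ satisfying \eqref{eq:rec}.
\begin{enumerate}
\item[(i)] If $y_0\le\alpha$ and $e_j\le\alpha$ for $j<J$, then $y_j\le L\alpha$ for $j\le J$. The constant $L$ depends only on an upper bound for $\alpha$.
\item[(ii)] If $e_j\to0$, then $y_j\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $k_0$ so that $L:=\theta^{-k_0/2}\ge2C_1(1+\alpha)(k_0+2)^2$. Suppose that $j<J$ and $y_i\le L\alpha$ for $i\le j$. With $k=\min(j,k_0)$ we have $m_{j,k}\le(k_0+2)\alpha$, whence $y_{j+1}\le L\alpha$. This proves (i).

In case (ii), item (i) with a large $\alpha$ shows that $y^*:=\sup y_j$ is finite. For fixed $k$, \eqref{eq:rec} gives $\limsup y_j\le2C_1\bigl(\theta^{k/2}y^*+\theta^k(y^*)^2\bigr)$. Let $k\to\infty$.
\end{proof}

\subsubsection*{Second step: proof of Theorem \ref{t:eps}}
Let $u$ be bounded on $Q_1$. We claim that for $4/3<s<\infty$, $2\le p<\infty$ and $1/2\le r<R\le1$,
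\begin{equation}\label{eq:absorb}
\|u\|_{s,p,Q_r}\le C\kappa\|u\|_{s,p,Q_R}+\frac{C(1+\kappa)}{(R-r)^5}\|u\|_{s,2,Q_R},
\end{equation}
where $C=C(s,p)$ and $\kappa:=\|1-\rho\|_{L^\infty(Q_R)}+\|u\|_{4,6,Q_R}$. Indeed, the momentum equation reads
$$\d_tu-\Delta u+\nabla P=\d_t\bigl((1-\rho)u\bigr)-\div(\rho v\otimes u).$$
With $\cL$ the Stokes solution operator of Appendix \ref{a:stokes}, set
$$U:=\d_t\cL\bigl(\one_{Q_R}(1-\rho)u\bigr)-\cL\,\div\bigl(\one_{Q_R}\rho v\otimes u\bigr).$$
By \eqref{eq:maxreg} and \eqref{eq:bilin}, $\|U\|_{s,e,Q_R}\le C\kappa\|u\|_{s,e,Q_R}$ for $e=2$ and $e=p$. The field $u-U$ satisfies the assumptions of Lemma \ref{l:interior} in $Q_R$, and \eqref{eq:absorb} follows. The same proof applies if all the cylinders, including the one in $\kappa$, are intersected with a half-space $\{t<t'\}$.
\smallbreak
Assume now the hypotheses of Theorem \ref{t:eps}, with $c_0\le\min(c_*,1)$. Let $m$ be the image of the measure $|\nabla u|^2\one_{Q_1}dz$ under $z\mapsto|z|$. Its mass is at most $\alpha^2$. By the weak type inequality for the maximal function on $\R$, there is $R\in]1/2,3/4[$ such that
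\begin{equation}\label{eq:slice}
m([R-\ell,R+\ell])\le C\alpha^2\ell\quad\hbox{for all }\ \ell>0.
\end{equation}
For $z\in Q_R$, let $r_z:=(R-|z|)/4$. If $r_z\le r\le1/4$, then $Q_r(z)$ lies in $Q_1$ and in the shell $\{R-5r\le|z'|\le R+5r\}$. So \eqref{eq:slice} gives $E(z,r)\le C\alpha$. Also $Y(z,1/4)\le4\alpha$. Lemmas \ref{l:decay} and \ref{l:seq}(i), used down to the last scale $\theta^J/4\ge r_z$, yield
\begin{equation}\label{eq:Ywhitney}
Y(z,r_z)\le C\alpha\quad\hbox{for all }\ z\in Q_R.
\end{equation}

Define
$$\cN(t'):=\sup_{z\in Q_R}\|u\one_{\{t<t'\}}\|_{4,6,Q_{r_z/2}(z)}.$$
Since $u$ is bounded, $\cN$ is continuous, and $\cN(-1)=0$. If $z'\in Q_{r_z}(z)$, then $z'\in Q_R$ and $r_{z'}\ge3r_z/4$. Hence $Q_{r_z}(z)$ is covered by an absolute number of cylinders $Q_{r_{z'}/2}(z')$, and
$$\|u\one_{\{t<t'\}}\|_{4,6,Q_{r_z}(z)}\le C\cN(t').$$
Apply the truncated form of \eqref{eq:absorb} with $(s,p)=(4,6)$, rescaled to the pair $Q_{r_z/2}(z)\subset Q_{r_z}(z)$. With \eqref{eq:Ywhitney}, we get
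$$\cN\le C_2(c_0+\cN)\cN+C_2(1+\cN)\alpha$$
for an absolute constant $C_2$. If $c_0$ is small, this gives $\cN\le2C_2(\cN^2+\alpha)$. By continuity, $\cN\le4C_2\alpha$ for all $t'$. For $z=0$ we have $r_z/2\ge1/16$, and Theorem \ref{t:eps} is proved. \qed

\subsubsection*{Third step: bounds on differences}
A local solution has no smoothing in time, and for rough $\rho$ this limits its regularity in space. However, the regularity that is known in a weak norm can be transferred to a strong one.

\begin{lemma}\label{l:diff}
Let $1<s\le2\le p<\infty$, and let $q\ge\max(10,2p)$ be finite with $1/s+1/q<1$. There are $\kappa>0$ and $C$, depending on these exponents, such that if $\|1-\rho\|_{L^\infty(Q_2)}+\|u\|_{q,q,Q_2}\le\kappa$, then for $0<\delta\le1/8$,
$$\sup_{|\zeta|\le\delta}\|\diamond_\zeta u\|_{s,p,Q_{1/2}}\le C\Bigl(\sup_{|\zeta|\le\delta}\|\diamond_\zeta u\|_{s,s,Q_1}+\delta^2\Bigr).$$
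\end{lemma}
\begin{proof}
Fix $\delta$. For $e\in\{s,p\}$ and $R\in[1/2,1]$, set $\omega_e(R):=\sup_{|\zeta|\le\delta}\|\diamond_\zeta u\|_{s,e,Q_R}$. Take $\varphi\in\cC_c^\infty(Q_1)$, even in $x$, with integral $1$. Split $u=W+w$, where
$$W(t,x):=\int\varphi(h,y)\,u(t+\delta^2h,x+\delta y)\,dh\,dy.$$
The kernels $\d_h\varphi$ and $\nabla^2_y\varphi$ are even in $y$ and have mean zero. So $w$, $\delta^2\d_tW$ and $\delta^2\nabla^2W$ are integrals of $\diamond_\zeta u$ over $|\zeta|\le\delta$, against measures of bounded mass. Thus
$$\|w\|_{s,e,Q_R}+\delta^2\|(\d_tW,\nabla^2W)\|_{s,e,Q_R}\le C\omega_e(R).$$
Since $\|W\|_{s,e,Q_R}\le C$, Inequality \eqref{eq:sob} gives
$$\delta^2\|v\cdot\nabla W\|_{s,e,Q_R}\le C\kappa\bigl(\omega_e(R)+\delta^2\bigr).$$

We use the mass equation to put the terms containing $W$ in nonconservative form:
$$\d_tu-\Delta u+\nabla P=f+\d_t\bigl((1-\rho)w\bigr)-\div(\rho v\otimes w),$$
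where $f:=(1-\rho)\d_tW-\rho v\cdot\nabla W$. Accordingly, set
$$U:=\cL(\one_{Q_R}f)+\d_t\cL\bigl(\one_{Q_R}(1-\rho)w\bigr)-\cL\,\div\bigl(\one_{Q_R}\rho v\otimes w\bigr).$$
We bound the differences of the first term by $C\delta^2\|(\d_t,\nabla^2)\cL(\one_{Q_R}f)\|$, and those of the other two terms by four times their norm. By \eqref{eq:maxreg}, and \eqref{eq:bilin} with $a=b=q$,
$$\|\diamond_\zeta U\|_{s,e,Q_R}\le C\kappa\bigl(\omega_e(R)+\delta^2\bigr)\quad\hbox{for }\ |\zeta|\le\delta,\ \ e\in\{s,p\}.$$
Lemma \ref{l:interior} applies to $\diamond_\zeta(u-U)$ in $Q_{R-\delta}$. For $1/2\le r\le R-2\delta$, we deduce that
$$\omega_p(r)\le C\kappa\,\omega_p(R)+C(R-r)^{-5}\bigl(\omega_s(1)+\delta^2\bigr).$$
This remains true if $0<R-r<2\delta$, because $\omega_p(r)\le C$. We choose $\kappa$ with $C\kappa\le1/2$ and apply Lemma \ref{l:iter}.
\end{proof}

\subsubsection*{Fourth step: a criterion for sequences}

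\begin{prop}\label{p:crit}
Let $1<s\le2\le p<\infty$. There is $c=c(s,p)>0$ with the following property. Let $(\rho_n,u_n)$ solve $(INS_{\chi_n})$ on $Q_{2r_0}$, with each $u_n$ in $L^\infty$ and $|\rho_n-1|\le c$. Assume that $(u_n)$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$, converges weakly to $u$, and satisfies
\begin{equation}\label{eq:hyp}
\lim_{r\to0}\,\limsup_{n\to\infty}\frac1r\int_{Q_r}|\nabla u_n|^2dz=0,\qquad\sup_n\|\diamond_\zeta u_n\|_{s,s,Q_{r_0}}=O(|\zeta|^\sigma)
\end{equation}
for some $\sigma\in]0,2]$. Then for some $r>0$, we have $u\in L^{10}(Q_r)$ and $\|\diamond_\zeta u\|_{s,p,Q_r}=O(|\zeta|^\sigma)$ as $\zeta\to0$.
\end{prop}
\begin{proof}
Fix $q$ and $\kappa$ as in Lemma \ref{l:diff}. Let $E_n$ and $Y_n$ be the scaled norms of $u_n$. The numbers $e_j:=\limsup_nE_n(\theta^jr_0)$ and $y_j:=\limsup_nY_n(\theta^jr_0)$ are finite and satisfy \eqref{eq:rec}. By \eqref{eq:hyp} and Lemma \ref{l:seq}(ii), both tend to $0$. Theorem \ref{t:eps} then provides $r_1>0$ such that $\|u_n\|_{4,6,Q_{r_1}}\le c$ for large $n$.

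Apply \eqref{eq:absorb}, rescaled to $Q_{r_1}$, with both exponents equal to $q$. If $c$ is small, the coefficient of the first term is at most $1/2$. By Lemma \ref{l:iter} and the bound in $L^\infty_tL^2_x$, the sequence $(u_n)$ is bounded in $L^q(Q_{r_1/2})$.

As $q>5$, the scaled norm $r^{1-5/q}\|u_n\|_{q,q,Q_{2r}}$ is at most $\kappa/2$ for some $r>0$ independent of $n$. We may assume that $c\le\kappa/2$. We apply Lemma \ref{l:diff} at that scale, use the second part of \eqref{eq:hyp}, and let $n\to\infty$.
\end{proof}

\subsection{The regularization process}
We now prove Proposition \ref{p:exist}. We use the classical fact that $(INS)$ with smooth data has a local smooth solution, which can be continued as long as $\|\nabla u\|_{L^2}$ stays bounded (see \cite{LS,Dan,PZZ}). By \eqref{eq:H1}, each phase with $\chi_n=1$ lasts at least $cn^{-4}$. When $\chi_n=0$ the density is frozen, and the system is linear and has a global smooth solution. The scheme is thus globally defined. Since $\|\nabla u_n\|_{L^2}\ge n$ while $\chi_n=0$, the energy equality gives $|\{\chi_n=0\}|\le Cn^{-2}$.

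After extraction, $u_n$ and $v_n:=\chi_nu_n$ converge weakly in $L^2(\R_+;\dot H^1)$ to the same limit $u$. By \eqref{eq:FGT} and lower semicontinuity, $u\in L^1_{loc}([0,\infty[;\hB)$.

As $\d_t\rho_n$ is bounded in $L^\infty(H^{-1})$, we may assume that $\rho_n\to\rho$ in $\cC([0,T];H^{-1}_{loc})$ for all $T$. This allows us to pass to the limit in $\rho_nv_n$, so $\rho$ is transported by $u$. The same argument applies to $\rho_n^2$. By the renormalization and uniqueness theorems of \cite{DPL}, the limit of $\rho_n^2$ is $\rho^2$, and $\rho\in\cC(\R_+;L^1_{loc})$. Hence $\rho_n\to\rho$ in $L^q_{loc}$ for all $q<\infty$.

Next, write
\begin{multline*}
(\rho_nu_n)(z)-(\rho_nu_n)(z-\zeta)\\=\rho_n(z)\bigl(u_n(z)-u_n(z-\zeta)\bigr)+\bigl(\rho_n(z)-\rho_n(z-\zeta)\bigr)u_n(z-\zeta).
\end{multline*}
Both terms tend to $0$ in $L^1_{loc}$ as $\zeta\to0$, uniformly in $n$. For the first one this follows from \eqref{eq:Nik} and the bound on $\nabla u_n$. For the second it follows from the compactness of $(\rho_n)$. So $\rho_nu_n\to\rho u$ in $L^1_{loc}$. As $(\rho_nu_n)$ is bounded in $L^\infty_tL^2_x\cap L^2_tL^6_x$, we get
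\begin{equation}\label{eq:strong}
\rho_nu_n\to\rho u\quad\hbox{locally in }L^3_{t,x}\hbox{ and in }L^5_tL^2_x.
\end{equation}
We can now pass to the limit in the momentum equation tested against divergence free fields, and in the energy inequality. \qed
\medbreak
We may also assume that $|\nabla u_n|^2dz$ converges weakly to a finite measure $\mu\ge|\nabla u|^2dz$. The first condition in \eqref{eq:hyp} then holds around every point outside
$$S[\mu]:=\Bigl\{z:\ \limsup_{r\to0}r^{-1}\mu(Q_r(z))>0\Bigr\}\cdotp$$
By Vitali's covering lemma, the set where this upper limit exceeds $\lambda$ has $\cP^1$ measure at most $C\mu(O)/\lambda$, for any open set $O$ containing it. In particular that set is Lebesgue negligible. As in \cite{CKN}, it follows that for every finite measure $\mu$,
\begin{equation}\label{eq:vitali}
S[\mu]\ \hbox{ is $\sigma$-finite for }\cP^1,\quad\hbox{and}\quad\cP^1(S[\mu])=0\ \hbox{ if }\ \mu\ll dz.
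\end{equation}

\subsection{Small density variations}
We prove Theorem \ref{t:CKN}. Here $1/2\le1-c_p\le\rho_n\le1$ everywhere, so \eqref{eq:strong} holds for $u_n$ itself, and for $v_n$. The main point is to show that $S[\mu]\subset S[|\nabla u|^2dz]$ for positive times.

\subsubsection*{First step: the pressure}
Fix $z_0=(t_0,x_0)$ with $t_0>0$, and let $T:=2t_0$. Let $\phi(t)$ be smooth, vanish near $0$, and equal $1$ for $t\ge t_0/2$. The field $V_n:=\phi u_n$ satisfies
$$\d_tV_n-\Delta V_n+\phi\nabla P_n=(1-\rho_n)\d_tV_n+f_n,\qquad f_n:=\phi'\rho_nu_n-\phi\rho_nv_n\cdot\nabla u_n.$$
With the operator $\mathcal T$ and the weighted norms $\|\cdot\|_{(r)}$ of \eqref{eq:weight}, this means that
\begin{equation}\label{eq:T}
(\d_tV_n,\nabla^2V_n,\phi\nabla P_n)=\mathcal T\bigl((1-\rho_n)\d_tV_n+f_n\bigr).
\end{equation}
The weighted space contains $L^2$ and $L^{5/4}$ of the strip $]0,T[\times\R^3$. So $\|\d_tV_n\|_{(r)}$ is finite. Moreover $\|f_n\|_{(r)}$ is bounded for fixed $r$, because $(u_n)$ is bounded in $L^2\cap L^{10/3}$ of the strip. If $c_p$ is small, the term $(1-\rho_n)\d_tV_n$ can be absorbed, and the left-hand side of \eqref{eq:T} is bounded. In particular,
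\begin{equation}\label{eq:L54}
(\d_tu_n,\nabla^2u_n,\nabla P_n)\ \hbox{ is bounded in }\ L^{5/4}_{loc}(]0,\infty[\times\R^3).
\end{equation}
By the strong convergence of $\rho_n$ and $v_n$, Identity \eqref{eq:T} passes to the weak limit. Absorbing once more, we obtain, with $C$ independent of $r$,
\begin{equation}\label{eq:Pweight}
\|\phi\nabla P\|_{(r)}\le C\|\phi'\rho u-\phi\rho u\cdot\nabla u\|_{(r)}.
\end{equation}

Normalize $P_n$ to have mean zero on a fixed ball. By \eqref{eq:L54} and Sobolev embedding, $(P_n)$ is locally bounded in $L^{5/4}_tL^2_x$. With \eqref{eq:strong}, the local energy equality of $(\rho_n,u_n)$ passes to the limit and gives
\begin{equation}\label{eq:LEI}
\d_t(\rho|u|^2)+\div\bigl((\rho|u|^2+2P)u\bigr)-\Delta|u|^2+2\mu=0.
\end{equation}
As $\mu\ge|\nabla u|^2dz$, this contains the local energy inequality.

\subsubsection*{Second step: the defect measure}
Assume that $z_0\notin S[|\nabla u|^2dz]$, and center all cylinders at $z_0$. Then $E(r)\to0$. Lemmas \ref{l:decay} and \ref{l:seq}(ii) apply to $(\rho,u)$ and give $Y(r)\to0$. Choose $r_0$ with $r_0^2<t_0/2$ and $E,Y\le1$ on $]0,r_0]$. Set
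$$A(r):=r^{-1/2}\|u\|_{\infty,2,Q_r},\qquad A^*(r):=1+\sup_{r\le R\le r_0}A(R),$$
and $\Pi(r):=r^{-1}\|\nabla P\|_{5/4,5/4,Q_r}$. In this step, constants may depend on the solution, $z_0$ and $r_0$, but not on $r\le r_0$.

For $r\le R\le r_0$, interpolation gives $\|u\cdot\nabla u\|_{5/4,5/4,Q_R}\le CRA^*(r)$. Splitting the right-hand side of \eqref{eq:Pweight} into dyadic shells, we get
$$r^{-2}\int_{Q_r}|\nabla P|^{5/4}dz\le C+C\sum_{k\ge0,\ 2^kr\le r_0}(2^kr)^{-3/4}A^*(r)^{5/4}.$$
Hence $\Pi(r)\le CA^*(r)$. Let $\bar P(t)$ be the mean of $P(t)$ on $B_r(x_0)$. The H\"older and Sobolev inequalities yield
\begin{align*}
r^{-2}\int_{Q_r}|u|^3dz&\le r^{-2}\|u\|_{6,2,Q_r}^{3/2}\|u\|_{2,6,Q_r}^{3/2}\le CYA^{1/2}(E+Y)^{3/2},\\
r^{-2}\int_{Q_r}|P-\bar P||u|\,dz&\le r^{-2}\|P-\bar P\|_{5/4,2,Q_r}\|u\|_{5,2,Q_r}\le C\,\Pi\,Y^{4/5}A^{1/5},
\end{align*}
all quantities being taken at $r$. Also $Z\le CY$. Testing \eqref{eq:LEI} with a standard cut-off between $Q_{r/2}$ and $Q_r$, we obtain
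\begin{equation}\label{eq:close}
A(r/2)^2+r^{-1}\mu(Q_{r/2})\le CY(r)^{4/5}A^*(r)^{6/5}.
\end{equation}
It follows that $A^*(r/2)\le A^*(r_0/2)+CA^*(r/2)^{3/5}$. As $A^*(r/2)$ is finite, it is bounded independently of $r$. Since $Y(r)\to0$, Inequality \eqref{eq:close} now shows that $z_0\notin S[\mu]$.

\subsubsection*{Third step: conclusion}
By the second step and \eqref{eq:L54}, Proposition \ref{p:crit} applies at $z_0$ with $s=5/4$ and $\sigma=2$. Dividing $\diamond_\zeta u$ by $|\zeta|^2$, with $\zeta=(h,0)$ or $\zeta=(0,y)$, we see that $\d_tu$ and all pure second derivatives of $u$ are in $L^{5/4}_tL^p_x$ near $z_0$. By polarization, so is $\nabla^2u$.

Let $S$ be the complement of the largest open set on which this holds locally. Then $S\subset S[|\nabla u|^2dz]$, so $\cP^1(S)=0$ by \eqref{eq:vitali}. The H\"older continuity of $u$ follows from the parabolic Sobolev embedding, because $8/5+3/p<2$.

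Finally, let $u_0\in H^2$. By \eqref{eq:H1}, there is $T_0>0$ such that $(u_n)$ is bounded in $L^\infty(0,T_0;H^1)\cap L^2(0,T_0;H^2)$, hence in $L^4(0,T_0;L^2\cap L^\infty)$. Let $\mathcal X_n$ be the norm of $(\d_tu_n,\nabla^2u_n)$ in $L^{5/4}(0,T_0;L^p)$. We have
$$u_n=e^{t\Delta}u_{0,n}+\cL\bigl((1-\rho_n)\d_tu_n-\rho_nv_n\cdot\nabla u_n\bigr),$$
with $\|\nabla^2e^{t\Delta}u_{0,n}\|_{L^p}\le Ct^{-3/4}$ on $]0,T_0[$ and
$$\|v_n\cdot\nabla u_n\|_{L^p}\le C\|u_n\|_{L^\infty}\|u_n\|_{L^p}^{1/2}\|\nabla^2u_n\|_{L^p}^{1/2}.$$
Since $\frac14+\frac18+\frac25<\frac45$, Inequality \eqref{eq:maxreg} gives $\mathcal X_n\le C(p)c_p\mathcal X_n+C(1+\mathcal X_n^{1/2})$. So $(\mathcal X_n)$ is bounded if $c_p$ is small, and the last assertion of the theorem follows. \qed

\subsection{Large density variations}
We prove Theorem \ref{t:large}. No pressure estimate is available now, and \eqref{eq:54} takes the place of \eqref{eq:L54}.

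\begin{cor}\label{c:reg}
There is $c=c(\beta)>0$ with the following property. Let $(\rho_n,u_n)$ be global smooth solutions of $(INS_{\chi_n})$ with bounded energies, such that $u_n\rightharpoonup u$ and $|\nabla u_n|^2dz\rightharpoonup\mu$. Let $z_0\notin S[\mu]$, with $t_0>0$. If $|\rho_n-\bar\rho|\le c\bar\rho$ on a fixed neighborhood of $z_0$, for some $\bar\rho>0$ and infinitely many $n$, then $z_0$ is a regular point of $u$.
\end{cor}
\begin{proof}
Choose $s>1$ close to $1$, and $p$ large, so that $\sigma:=\frac54(\frac2s-1)$ satisfies $\sigma-3/p>1+\beta$. Interpolating \eqref{eq:54} with the local $L^2$ bound gives the second condition in \eqref{eq:hyp}. The change of unknowns
$$(\rho,u)\mapsto(\rho/\bar\rho,\ \bar\rho u)(t_0+\bar\rho t,\,x_0+x)$$
preserves the form of the system and both conditions in \eqref{eq:hyp}. Proposition \ref{p:crit} shows that, near $z_0$, $u$ is in $L^{10}$ and $\diamond_\zeta u$ is $O(|\zeta|^\sigma)$ in $L^s_tL^p_x$.

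As the mollifier is even, $(J_{\ell/2}-J_\ell)u$ is locally $O(\ell^\sigma)$ in $L^s_tL^p_x$. Hence
$$(J_{\ell/2}^2-J_\ell^2)u=(J_{\ell/2}+J_\ell)(J_{\ell/2}-J_\ell)u$$
is locally $O(\ell^{\sigma-3/p-1-\beta})$ in $L^s_t\cC^{1,\beta}_x$. It remains to sum over small dyadic $\ell$.
\end{proof}

\subsubsection*{Proof of item (i)}
Fix $T>0$, and let $\psi_n$ be the flow of $v_n$. Let $G_n$ and $G$ be the functions of Lemma \ref{l:traj} for $v_n$ and $u$. By \eqref{eq:FGT} and Fatou's lemma, $|\{\liminf G_n>\lambda\}|\le C\lambda^{-3}$. By \eqref{eq:vitali}, $\cP^3(S[\mu])=0$. So almost every $a$ with $\rho_0(a)>0$ has the following properties:
\begin{itemize}
\item $\rho_0$ is continuous at $a$;
\item $G(a)<\infty$, and the trajectory of $a$ avoids $S[\mu]$ on $[0,T]$;
\item $G_n(a)\le L$ along a subsequence, where $L$ and the subsequence depend on $a$.
\end{itemize}
Along that subsequence, the curves $\psi_n(\cdot,a)$ are bounded in $H^1(0,T)$. We may assume that they converge uniformly to some $\gamma$. Since $|v_n-J_\ell v_n|\le\ell\,g[v_n]$,
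$$\Bigl|\psi_n(t,a)-a-\int_0^t(J_\ell v_n)(\tau,\psi_n(\tau,a))\,d\tau\Bigr|\le\ell L.$$
Let $n\to\infty$, then $\ell\to0$, using $u\in L^1(0,T;\cC_b)$. We find that $\gamma$ is an integral curve of $u$ starting at $a$. By \eqref{eq:gronwall}, $\gamma=\psi(\cdot,a)$.

Set $\bar\rho:=\rho_0(a)$. There is $r>0$ such that $|\rho_{0,n}-\bar\rho|\le c\bar\rho$ on $B_r(a)$ for large $n$. By \eqref{eq:gronwall} for $v_n$, the same inequality holds for $\rho_n(t)$ on the ball of radius $re^{-L}$ around $\psi_n(t,a)$. For large $n$ in the subsequence, it therefore holds on a fixed tube around the trajectory of $a$. By Corollary \ref{c:reg}, the point $(t,\psi(t,a))$ is regular for all $t\in]0,T[$.

As $T$ is arbitrary, the first assertion follows. If $S_t$ denotes the set of non-regular points at time $t$, then
$$\int_{S_t}\rho(t,x)\,dx=\int\one_{S_t}(\psi(t,a))\,\rho_0(a)\,da=0.$$

\subsubsection*{Proof of item (ii)}
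Take $T_n\uparrow T$, and let $(\rho_n,u_n)$ solve $(INS_{\chi_n})$ with the same data as $(\rho,u)$ and $\chi_n=\one_{[0,T_n[}$. Then $u_n=u$ before $T_n$, and $\rho_n(t)=\rho(\min(t,T_n))$. We extract weak limits of $u_n$ and of $|\nabla u_n|^2dz$, and call the latter $\mu$.

By \eqref{eq:FGT}, Lemma \ref{l:first} applies to $u$. For $\cH^2$-almost every $x$, it provides $a$ and $L$ such that $\psi(T,a)=x$ and
$$|\rho(t,y)-\rho_0(a)|\le L\|\nabla\rho_0\|_{L^\infty}|y-\psi(t,a)|\quad\hbox{for all }\ t<T,\ y\in\R^3.$$
So $|\rho_n-\rho_0(a)|\le c\rho_0(a)$ on a fixed neighborhood of $(T,x)$ for large $n$. By \eqref{eq:vitali}, $(T,x)\notin S[\mu]$ for $\cH^2$-almost every $x$. Corollary \ref{c:reg} thus gives the required ball for $\cH^2$-almost every $x$. The set $\Sigma$ of points that have no such ball is closed. \qed

\begin{appendix}

\section{Stokes estimates}\label{a:stokes}

We collect here some standard linear facts. Let $I$ be a bounded time interval, and write $\|\cdot\|_{s,p}$ for the norm of $L^s(I;L^p(\R^3))$. For $f$ supported in $I\times\R^3$, set
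$$\cL f(t):=\int_{-\infty}^te^{(t-\tau)\Delta}\,\mathbb Pf(\tau)\,d\tau.$$
Maximal regularity \cite{GS} states that for $1<s,p<\infty$,
\begin{equation}\label{eq:maxreg}
\|(\d_t\cL f,\nabla^2\cL f)\|_{s,p}\le C(s,p)\|f\|_{s,p}.
\end{equation}
Let $a,b$ be finite, with $2/a+3/b\le1$, $1/s+1/a<1$ and $1/p+1/b\le1$. Then
\begin{equation}\label{eq:bilin}
\|\cL\,\div(v\otimes w)\|_{s,p}\le C\|v\|_{a,b}\|w\|_{s,p}.
\end{equation}
Indeed, $\|e^{t\Delta}\mathbb P\div(v\otimes w)\|_{L^p}\le Ct^{-\frac12-\frac3{2b}}\|v\|_{L^b}\|w\|_{L^p}$. On bounded intervals the kernel is at most $Ct^{-1+1/a}$, and the Hardy-Littlewood-Sobolev inequality applies.

For $5<q<\infty$, $1<s,p<q$ and $1/2\le R\le1$, we have
\begin{equation}\label{eq:sob}
\|v\cdot\nabla W\|_{s,p,Q_R}\le C\|v\|_{q,q,Q_R}\|(W,\d_tW,\nabla^2W)\|_{s,p,Q_R}.
\end{equation}
To see this, extend $W$ to a compactly supported function with comparable norms. Then $\nabla W$ is the convolution of $(\d_t-\Delta)W$ with the gradient of the heat kernel, which is locally in $L^{q'}_{t,x}$. The inequalities of Young and H\"older give \eqref{eq:sob}.

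Let $\mathcal T:=(\d_t\cL,\nabla^2\cL,{\rm Id}-\mathbb P)$. Uniformly in $r>0$, $T$ and $z_0$,
\begin{equation}\label{eq:weight}
\|\mathcal Tf\|_{(r)}\le C\|f\|_{(r)},\quad\hbox{where}\quad\|f\|_{(r)}^{5/4}:=\int_0^T\!\!\int\frac{|f(z)|^{5/4}}{(r+|z-z_0|)^2}\,dx\,dt.
\end{equation}
Indeed, since $2<3$, the weight is uniformly in the Muckenhoupt class $A_1(\R^3)$ at each time. So $\mathbb P$ is bounded \cite[Ch. V]{Ste}. Since $2<5$, the weight is also uniformly in the parabolic class $A_1$. So $\nabla^2(\d_t-\Delta)^{-1}$ is bounded, see for instance \cite{DK}.

The next interior estimate goes back to {\scshape Serrin} \cite{Ser}.

\begin{lemma}\label{l:interior}
Let $s\ge1$ and $0<r<R\le1$. If $\div H=0$ and $(\d_t-\Delta)\curl H=0$ in $Q_R$, then
$$\|H\|_{s,\infty,Q_r}\le C(R-r)^{-5}\|H\|_{s,1,Q_R}.$$
The same holds if both cylinders are intersected with $\{t<t'\}$.
\end{lemma}
\begin{proof}
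Let $\ell:=(R-r)/2$. A caloric function is reproduced by convolution with a smooth kernel supported in a backward cylinder of size $\ell$. Moving two derivatives onto that kernel gives $|\nabla\curl H|\le C\ell^{-7}\|H\|_{1,1,Q_R}$ on $Q_{r+\ell}$, and only earlier times are involved. Since $-\Delta H=\curl\curl H$, we have for $(t,x)\in Q_r$
$$|H(t,x)|\le C\ell^{-3}\|H(t)\|_{L^1(B_R)}+C\ell^2\|\nabla\curl H(t)\|_{L^\infty(B_{r+\ell})}.\qedhere$$
\end{proof}

We also used the following iteration lemma \cite[Lemma V.3.1]{Gia}.

\begin{lemma}\label{l:iter}
Let $\Phi\ge0$ be bounded on $[1/2,1]$. If $\Phi(r)\le\frac12\Phi(R)+M(R-r)^{-5}$ whenever $1/2\le r<R\le1$, then $\Phi(1/2)\le CM$ for an absolute constant $C$.
\end{lemma}

\section{A one-sided Lipschitz estimate}

For Lebesgue measure, the following lemma is essentially contained in \cite{BCD,Gal}. The proof below also covers two-dimensional measures.

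\begin{lemma}\label{l:g}
Let $d\in\{2,3\}$, and let $\nu$ be a Borel measure on $\R^3$ with $\nu(B_r(x))\le C_0r^d$ for all balls. Then
$$\|g[w]\|_{L^{d,\infty}(\nu)}\le CC_0^{1/d}\|w\|_{\hB}.$$
\end{lemma}
\begin{proof}
Let $w_j:=\dot\Delta_jw$. Tile $\R^3$ by cubes $K$ of side $2^{-j}$ and center $x_K$, and set $c_K:=\sup_K(|w_j|+2^{-j}|\nabla w_j|)$. Sobolev's inequality on each cube and Bernstein's inequality give
$$\sum_Kc_K^2\le C2^{3j}\|w_j\|_{L^2}^2.$$
We claim that $g[w_j](x)\le C\sup_Kc_K/|x-x_K|$. If $|x-y|\le2^{-j}$, the difference quotient is at most $2^jc_K$ for some cube with $|x-x_K|\le C2^{-j}$. Otherwise it is at most $2c_K/|x-y|$ for a cube containing $x$ or $y$, and then $|x-x_K|\le C|x-y|$.

The set $\{g[w_j]>\lambda\}$ is therefore covered by the balls with center $x_K$ and radius $Cc_K/\lambda$. Since $d\ge2$,
$$\lambda^d\,\nu\bigl(\{g[w_j]>\lambda\}\bigr)\le CC_0\sum_Kc_K^d\le CC_0\bigl(2^{3j/2}\|w_j\|_{L^2}\bigr)^d.$$
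Finally, $g[w]\le\sum_jg[w_j]$, and $L^{d,\infty}(\nu)$ is normable.
\end{proof}
\end{appendix}

\end{document}
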